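# Black holes held in static equilibrium by magnetic monopoles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct static, asymptotically flat solutions of the $\mathrm{SU}(2)$ Einstein–Yang–Mills–Higgs equations with $n$ non-degenerate horizons and no struts. Each black hole lies inside a monopole. The ratio of their masses can be prescribed, so the matter may carry an arbitrarily small fraction of the total. The equilibrium is located by computing the asymptotics of a reduced energy near infinity in the monopole moduli space.

**Contents.** 1. Introduction. 2. Polygonal monopoles. 3. The reduced energy. 4. Gluing space and pregluing configurations. 5. True solution. Appendix A. Linear analysis.

## 1. Introduction

This paper shows that any number of non-extremal black holes can remain at rest in the standard theory of gravitating magnetic monopoles.

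The fields of the theory are a Lorentzian metric $\mathbf g$, an $\mathrm{SU}(2)$ connection $A$ with curvature $F$, and an adjoint Higgs field $\Phi$. We identify $\mathfrak{su}(2)$ with Euclidean $\mathbb R^3$, with bracket $[\xi,\eta]=\eta\times\xi$. With unit gauge coupling and Newton constant $\varepsilon/4\pi$, the *Einstein–Yang–Mills–Higgs equations* are

$$
\operatorname{Ric}(\mathbf g)=2\varepsilon\mathcal T,\qquad \mathcal T_{ab}=\langle F_{ac},F_b{}^c\rangle+\langle\nabla_a\Phi,\nabla_b\Phi\rangle+\big(W(\Phi)-\tfrac12|F|^2\big)\mathbf g_{ab},\tag{1.1}
$$

$$
\mathcal E:=\big(d_A^*F+[\Phi,\nabla\Phi],\ \nabla^*\nabla\Phi+W'(\Phi)\big)=0.\tag{1.2}
$$

Here $|F|^2=\frac12\langle F_{ab},F^{ab}\rangle$ and $W=\frac\lambda4(|\Phi|^2-v^2)^2$, with $\lambda>0$ and, until §4, $v=1$. This matter satisfies the dominant energy condition.

A *static solution* consists of a connected Riemannian 3-manifold $(\Sigma,g)$ with compact boundary, a function $N$, and fields $(A,\Phi)$ on $\Sigma$, such that $\mathbf g=-N^2dt^2+g$ solves (1.1)–(1.2). All data are smooth up to the boundary, with $N>0$ in the interior and $N=0$ on $\partial\Sigma$. The components of $\partial\Sigma$ are the *horizons*, and a horizon is *non-degenerate* if $dN\ne0$ along it.

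We call the solution *asymptotically flat* if $\Sigma$ has a single Euclidean end, on which $g-\delta$ and $N-1$ lie in the weighted space $W^{2,6}_{-3/5}$ and $|\Phi|\to1$, and if the matter has finite energy. The *magnetic charge* is the degree of $\Phi/|\Phi|$ at infinity.

In vacuum there can be only one non-degenerate horizon [BM]. In Einstein–Maxwell theory the only static solutions with several horizons are those of Majumdar and Papapetrou, and their horizons are degenerate [CT]. See [He] for the corresponding stationary problem.

For (1.1)–(1.2), black holes inside a spherical monopole were found in [LNW, BFM]. Non-spherical black holes were obtained perturbatively by Ridgway and Weinberg [RiW] and numerically by Hartmann, Kleihaus and Kunz [HKK]. These all have a single horizon. Oliynyk [O] proved the existence of the weakly gravitating spherical monopole. We know of no solution of (1.1)–(1.2) in the literature, rigorous or numerical, with more than one non-degenerate horizon.

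The closest results concern other equations. Herdeiro and Radu [HR] found numerically two black holes balanced by a scalar field whose potential takes negative values. Static vacuum solutions with many horizons have recently been constructed for positive cosmological constant; see [LR, S] and the work of Ozuch discussed in [LR]. These are not asymptotically flat.

Our main result is the following.

**Theorem 1.1.** *Let $n\ge2$ and $M>0$. There is $\tau_0>0$ such that if $0<\tau<\tau_0$, $\lambda=\tau\varepsilon$, and $\varepsilon>0$ is sufficiently small, then (1.1)–(1.2) have a static, asymptotically flat solution of magnetic charge $n$ with the following properties.*

1. *$\Sigma$ is the complement of $n$ disjoint open balls in $\mathbb R^3$, and each boundary sphere is a non-degenerate horizon.*
2. *As $\varepsilon\to0$, each horizon has area $16\pi(\varepsilon M)^2(1+o(1))$, and the energy of the matter is $4\pi n+o(1)$.*

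Each black hole thus has mass approximately $4\pi M$, against $4\pi$ for each monopole, and $M$ is arbitrary. The threshold for $\varepsilon$ is locally uniform in $\tau$, so the solutions exist for an open set of couplings.

The equilibrium comes from a competition between two forces. For a solution of the Bogomolny equation on $\mathbb R^3$, of charge $n$ and centred at the origin, put $U=\frac12(|\Phi|^2-1)$ and

$$
V_G=-\tfrac12\int|\nabla U|^2,\qquad V_H=\lim_{T\to\infty}\Big(\int_{|x|<T}U^2-4\pi(n^2T-n^3\log T)\Big).\tag{1.3}
$$

These are its gravitational energy and its renormalized Higgs potential energy.

**Theorem 1.2.** *For large $R$ there is a monopole $c_R$ of charge $n$, consisting of unit monopoles near the vertices of a regular $n$-gon of radius $R$, such that*

$$
V_G(c_R)=V_G^\infty-C_1R^{-1}+O(R^{-2}),\qquad V_H(c_R)\le-C_2R,
$$

*where $V_G^\infty$ is a constant and $C_1,C_2>0$.*

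This is a first-order form of the attraction and repulsion observed numerically in [HKK].

### 1.1. Overview of the construction

The main idea is taken from Kottke and Singer [KS]. They resolve a degenerating family of monopoles into non-abelian cores and an interstitial region carrying an abelian Dirac monopole. The Dirac field supplies the first correction to each core, and asymptotic questions on the moduli space become integrals over the cores. We use this scheme twice.

In §§2–3 the large parameter is $R$. The Dirac field lowers the mass of each core to $v_R=1-\mathrm{const}/R$. An integration by parts converts the long-range integral $V_G$ into one concentrated on the cores, where it scales as $v_R^3$. This determines the sign of the gravitational force. The Higgs potential repels, and it dominates at large distances.

In §§4–5 we keep $R$ bounded and let $\varepsilon\to0$. The whole monopole is now the interstitial field, and the cores are Schwarzschild black holes with radius of order $\varepsilon$. A third scale, $\varepsilon^{-1/2}$, appears because the Higgs field is massive. Under dihedral symmetry the equations can be solved up to two scalar obstructions. To leading order these are the partial derivatives of a reduced energy, and a degree argument makes both vanish.

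We need only leading terms, so weighted Sobolev spaces replace the polyhomogeneous calculus of [KS]. The gluing estimate of §2 goes back to Taubes [JT], and polygonal monopoles were studied through rational maps in [HMM]. The insertion of a small black hole where the force on it vanishes is due to Hintz [Hi] in the dynamical setting, and appears for static metrics in [LR, S].

### 1.2. Outlook: unequal masses and stability

We treat weak coupling and equal masses only. Removing the symmetry would require control of the relative phases of the monopoles, which form the Gibbons–Manton torus bundles of [KS]. We make no claim of stability. The forces described above suggest that the size of the polygon is an unstable mode.

## 2. Polygonal monopoles

### 2.1. The moduli space

In §§2–3 the metric is Euclidean and $r=|x|$. A *monopole* of charge $n$ is a solution of $\mathcal B:=*F-\nabla\Phi=0$ with $|\Phi|\to1$ and energy $4\pi n$. It solves (1.2) with $W=0$. Let $\mathcal N_n$ be the space of gauge equivalence classes of monopoles. For any pair $(A,\Phi)$ and $u=(a,\phi)$, set

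$$
D\xi=(\nabla\xi,[\Phi,\xi]),\qquad Lu=(*d_Aa-\nabla\phi-[a,\Phi],\ D^*u).
$$

We use the following standard facts [JT, T1, T2, AH], [KS, §2 and Appendix C].

**(M1)** $\mathcal N_n$ is a smooth manifold, with the topology of smooth convergence on compact sets modulo gauge. At a monopole, the $L^2$ kernel of $L$ has dimension $4n$. It contains the phase mode $\zeta_0=(\nabla\Phi,0)$ and the translation modes $\zeta_1,\zeta_2,\zeta_3$. Its quotient by $\zeta_0$ is the tangent space.

**(M2)** Near infinity put $\mathsf e=\Phi/|\Phi|$, and split $u=u^\parallel+u^\perp$ accordingly. Then $\nabla\mathsf e$ decreases rapidly, and $|\Phi|=1-n/r+\cdots$ has a multipole expansion. A solution of $Lu=0$ which decays like some negative power of $r$ is $O(r^{-2})$, with $u^\perp$ rapidly decreasing. It is $O(r^{-3})$ if it is orthogonal to $\zeta_0,\dots,\zeta_3$. These expansions may be differentiated and are locally uniform on $\mathcal N_n$. Nearby points of $\mathcal N_n$ are represented in Coulomb gauge by a smooth family $(A,\Phi)+u$, with $u=O(r^{-2})$ and $u^\perp$ rapidly decreasing.

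**(M3)** For any pair, $LL^*$ and $L^*L$ differ from $\nabla^*\nabla-(\operatorname{ad}\Phi)^2$ by zeroth order terms. These are brackets with the components of $\mathcal B$ and of $*F+\nabla\Phi$ respectively.

The spherical monopole with $|\Phi|\to v$, said to have *mass* $v$, is

$$
A=-\Big(1-\frac{vr}{\sinh vr}\Big)[\mathsf e,d\mathsf e],\qquad \Phi=\Big(v\coth vr-\frac1r\Big)\mathsf e,\qquad \mathsf e=x/r.\tag{2.1}
$$

### 2.2. Gluing

Let $\Gamma\subset\mathrm O(3)$ be generated by the rotation through $2\pi/n$ about the $x_3$-axis and the reflections $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$. Let $\vartheta:\Gamma\to\mathrm O(3)$ be the homomorphism which kills the rotation and sends the two reflections to themselves. An element $g\in\Gamma$ acts on the trivial adjoint bundle by $\det(g)\vartheta(g)$, and on Higgs fields with a further factor $\det g$. This action preserves the Bogomolny equation and (1.1)–(1.2).

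Let $q_0,\dots,q_{n-1}$ be the orbit of $q_0=(R,0,0)$, and put

$$
r_j=|x-q_j|,\qquad v_R=1-\sum_{j\ne0}|q_0-q_j|^{-1}.
$$

**Proposition 2.1.** *For large $R$ there is a $\Gamma$-invariant monopole $c_R=(A_R,\Phi_R)$ of charge $n$, continuous in $R$, with the following properties.*

(a) *$|\Phi_R|=\min_j(\coth r_j-1/r_j)+O(R^{-1})$ uniformly. On $\{r_j\le1\}$, $c_R$ differs by $O(R^{-2})$, in every $C^k$ norm, from the spherical monopole of mass $v_R$ centred at $q_j$.*

(b) *$\int|[\Phi_R,\nabla\Phi_R]|^2=nJv_R^3+O(R^{-2})$ for a constant $J>0$.*

(c) *The $\Gamma$-invariant part of $\ker L$ is one-dimensional.*

*Proof. The Dirac monopole.* First take $R=1$. Normalize the map $((x_1+ix_2)^n-1,\,x_3)$ to a unit field $\mathsf e$ on $\mathbb R^3\setminus\{q_j\}$. By linear interpolation, modify it equivariantly so that it equals $(x-q_0)/r_0$ near $q_0$. The connection $-[\mathsf e,d\mathsf e]$ makes $\mathsf e$ parallel, and its curvature is $\mathsf e^*(\mathrm{area})\,\mathsf e$.

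Put $\phi_D=1-\sum1/r_j$. The closed form $*d\phi_D-\mathsf e^*(\mathrm{area})$ extends smoothly over the $q_j$, so it equals $d\alpha$ for a smooth 1-form $\alpha$. After averaging and adding an exact form, we may take $\alpha$ equivariant and zero at each $q_j$. Then

$$
(A_D,\Phi_D)=(-[\mathsf e,d\mathsf e]+\alpha\mathsf e,\ \phi_D\mathsf e)
$$

is an invariant singular solution of the Bogomolny equation. For general $R$, pull back $\mathsf e$ and $\alpha$ by $x\mapsto x/R$ and define $\phi_D$ by the same formula. On $r_j\le cR$, for a small constant $c$, both $\alpha$ and $\phi_D-v_R+1/r_j$ are $O(r_j/R^2)$, with gradients $O(R^{-2})$.

*The cores.* Add to $(A_D,\Phi_D)$ the exponentially decaying parts of (2.1),

$$
\Big(\frac{v_Rr_j}{\sinh v_Rr_j}[\mathsf e,d\mathsf e],\ \ v_R(\coth v_Rr_j-1)\mathsf e\Big),
$$

cut off in $cR/2\le r_j\le cR$. Near $q_j$ the result is the spherical monopole of mass $v_R$ plus $(\alpha,\phi_D-v_R+1/r_j)\mathsf e$. Multiply this last term by a cutoff which vanishes for $r_j\le1$ and equals $1$ for $r_j\ge2$.

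We obtain a smooth invariant pair with uniformly bounded geometry. Away from the cutoffs, $\mathcal B$ consists of products of the two kinds of term just described. Hence $\mathcal B$ and its derivatives are $O(R^{-2}\sum e^{-r_j/2})$. Statements (a) and (b) hold for this pair, since the integral in (b) equals $Jv^3$ for (2.1) by scaling.

*The correction.* By (M3) and the Kato and Sobolev inequalities, $\|\xi\|_6\le C\|L^*\xi\|_2$ for large $R$. So for $f\in L^{6/5}\cap L^2$ the Lax–Milgram lemma gives $u=L^*\xi$ with $Lu=f$ and $\|u\|_2\le C\|f\|_{6/5}$. The second formula of (M3) gives $\|\nabla u\|_2\le C(\|f\|_2+\|u\|_2)$.

The quadratic term of the Bogomolny equation maps $H^1\times H^1$ to $L^{6/5}\cap L^2$. The contraction principle therefore yields a unique small correction $u$ of this form, with $\|u\|_{H^1}=O(R^{-2})$. Interior estimates give the same bound in $C^k$. Uniqueness gives invariance and, with local compactness, continuity in $R$. The correction changes $[\Phi,\nabla\Phi]$ by $O(R^{-2})$ in $L^2$, so (a) and (b) persist.

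*The kernel.* Cut off the four modes of each core at radius comparable to $R$. They span a $\Gamma$-invariant space $S$ of dimension $4n$. The modes decay like $r_j^{-2}$, so $\|L\zeta\|_{6/5}\le CR^{-1/2}\|\zeta\|_2$ on $S$, where $L$ is now taken at $c_R$. Since

$$
|\langle\zeta,L^*\xi\rangle|\le C\|L\zeta\|_{6/5}\|L^*\xi\|_2,
$$

orthogonal projection $S\to\ker L$ is injective. By (M1) it is an isomorphism of representations.

The stabilizer of $q_0$ is generated by the two reflections. It acts on the phase mode by the determinant and on the translation modes as on vectors. Only the radial translation is invariant, which proves (c). ∎

## 3. The reduced energy

The group $\Gamma$ acts smoothly on $\mathcal N_n$. By Proposition 2.1(c), the path $c_R$ lies in a one-dimensional component $\mathcal C$ of the fixed-point set. Monopoles in $\mathcal C$ have no dipole term, so $|\Phi|=1-n/r+O(r^{-3})$.

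A tangent vector $\zeta=(a,\phi)$ to $\mathcal C$ is invariant. It is therefore orthogonal to $\zeta_0,\dots,\zeta_3$, and so is $O(r^{-3})$. Thus $V_G$ and $V_H$ are smooth functions on $\mathcal C$. Writing $\dot U=\langle\Phi,\phi\rangle$, we have

$$
\Delta U=|F|^2,\qquad \Delta\dot U=2\langle F,d_Aa\rangle,\qquad dV_G(\zeta)=\int U\Delta\dot U,\qquad dV_H(\zeta)=2\int U\dot U.\tag{3.1}
$$

### 3.1. Proof of Theorem 1.2

The flux of $|\Phi|^2\nabla U$ through the sphere at infinity is $4\pi n$. Its divergence is

$$
2|\nabla U|^2+|\Phi|^2|\nabla\Phi|^2=3|\nabla U|^2+|[\Phi,\nabla\Phi]|^2 .
$$

Hence

$$
V_G=-\frac{2\pi n}3+\frac16\int|[\Phi,\nabla\Phi]|^2,
$$

and the first assertion follows from Proposition 2.1(b).

For the second, put $\psi=1-|\Phi|\in[0,1]$, so that $U^2=\psi^2-\psi^3+\frac14\psi^4$. By Kato's inequality $|\Phi|$ is subharmonic, and near infinity $\Delta|\Phi|=|\Phi||\nabla\mathsf e|^2$. Thus

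$$
\psi(x)=\int|x-x'|^{-1}d\sigma(x')
$$

for a rapidly decreasing positive measure $\sigma$ of mass $n$, with centre of mass $0$. Let $I=\int|x'|\,d\sigma$. We estimate the three terms of $U^2$.

First, integration in $x$ followed by Jensen's inequality gives

$$
\int_{r<T}\psi^2=4\pi n^2T-2\pi\iint|x'-x''|\,d\sigma\,d\sigma+o(1)\le4\pi n^2T-2\pi nI+o(1).
$$

Second, the mean of $\psi$ over the sphere of radius $r$ is $\int\max(r,|x'|)^{-1}d\sigma\ge n/r-I/r^2$. By Jensen's inequality again,

$$
\int_{r<T}\psi^3\ge4\pi\int_I^T\Big(\frac{n^3}{r}-\frac{3n^2I}{r^2}\Big)dr\ge4\pi n^3\log(T/I)-12\pi n^2 .
$$

Third, $\int\psi^4\le C$, since $\psi\le1$ and the weak $L^3$ norm of $\psi$ is at most $Cn$.

Together these give $V_H\le-2\pi nI+4\pi n^3\log I+C$. Finally $n^2/I\le\psi(0)=O(1/R)$, by the Cauchy–Schwarz inequality and Proposition 2.1(a). So $I\ge cR$, and the second assertion follows. ∎

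### 3.2. Point masses

By Theorem 1.2 the path $c_R$ leaves every compact subset of $\mathcal C$. Hence $\mathcal C$ is a line, and we choose a coordinate $s$ on it with $s(c_R)\to+\infty$. Every point with $s$ large is some $c_R$, and $R\to\infty$ as $s\to\infty$. From now on $\zeta=\partial_s$.

For $b>0$ let $p_0,\dots,p_{n-1}$ be the orbit of $p_0=(b,0,0)$, and put $\varrho_j=|x-p_j|$. The *reduced energy* is

$$
\mathcal V(s,b)=V_G+\tau V_H+4\pi nM\,U(p_0)-4\pi M^2\sum_{i<j}|p_i-p_j|^{-1}.
$$

By (3.1) and symmetry,

$$
\partial_s\mathcal V=\int\Big(U-M\sum_j\varrho_j^{-1}\Big)\Delta\dot U+2\tau\int U\dot U,\tag{3.2}
$$

$$
\partial_b\mathcal V=4\pi nM\,\partial_1w(p_0),\qquad w=U-M\sum_{j\ne0}\varrho_j^{-1}.\tag{3.3}
$$

**Proposition 3.1.** *There is $\tau_0>0$ such that for each $\tau\in(0,\tau_0)$ there is a rectangle*

$$
\mathcal Q=\{s_0\le s\le s_1,\ |b-b(s)|\le\delta\}
$$

*with $b(s)$ smooth, on whose sides*

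$$
\partial_s\mathcal V>0\ \text{ at } s=s_0,\qquad \partial_s\mathcal V<0\ \text{ at } s=s_1,\qquad \pm\partial_b\mathcal V>0\ \text{ at } b=b(s)\pm\delta .
$$

*On $\mathcal Q$ the points $p_j$ are more than distance $4$ apart.*

*Proof.* For the spherical monopole, $U$ has a non-degenerate minimum $-\frac12$ at the centre. The last term of $\mathcal V$ is $O(1/R)$ in $C^2$ for $|b-R|\le1$. By Proposition 2.1(a), for a small fixed $a$ and all large $R$, the function $\mathcal V(c_R,\cdot)$ has positive second derivative on $|b-R|\le a$. It has a minimum there, at $R+o(1)$.

This is its only critical point with $|\Phi(p_0)|<a/6$, so it is a well-defined smooth function $b(s)$. It does not depend on $\tau$.

Let $\mathcal V_0(s)$ be the value of $\mathcal V(s,b(s))$ at $\tau=0$. Then $\mathcal V_0(s)\to\mathcal V^\infty:=V_G^\infty-2\pi nM$. Comparing with $b=R$, where $U(p_0)=-\frac12+O(R^{-4})$, and using Theorem 1.2, we get

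$$
\mathcal V_0\le\mathcal V^\infty-C_1R^{-1}+O(R^{-2})<\mathcal V^\infty .
$$

So $\mathcal V_0'(s_0)>0$ at some large $s_0$. Choose $\tau_0$ so that $(\mathcal V_0+\tau V_H)'(s_0)>0$ for $0<\tau<\tau_0$.

For each such $\tau$, Theorem 1.2 gives $\mathcal V_0+\tau V_H\to-\infty$, so its derivative is negative at some $s_1>s_0$. Since $\partial_b\mathcal V=0$ along $b=b(s)$, these derivatives equal $\partial_s\mathcal V$. Now take $\delta$ small. ∎

## 4. Gluing space and pregluing configurations

Fix $\tau$ and $\mathcal Q$, and put

$$
\mu=\sqrt{2\lambda},\qquad v=1-n\mu,\qquad m=\varepsilon M .
$$

If $(\mathbf g,A,\Phi)$ is a solution with constants $(\varepsilon,\lambda,v)$, then $(v^2\mathbf g,A,\Phi/v)$ is a solution with constants $(\varepsilon v^2,\lambda,1)$. It therefore suffices to solve the equations with this value of $v$, along any sequence with $\varepsilon\to0$ and $\lambda/\varepsilon\to\tau$. All estimates below are uniform on $\mathcal Q$, and $\lesssim$ means inequality up to a constant independent of $\varepsilon$.

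### 4.1. Gluing space

The static equations are unchanged if $-N^2dt^2$ is replaced by $N^2dt^2$, so we work in Riemannian signature. For $\mathbf g=e^{2\nu}dt^2+e^{-2\nu}\gamma$, the Ricci tensor has components

$$
\operatorname{Ric}_{tt}=-e^{4\nu}\Delta_\gamma\nu,\qquad \operatorname{Ric}_{ij}=\operatorname{Ric}(\gamma)_{ij}-2\nu_i\nu_j+(\Delta_\gamma\nu)\gamma_{ij}.\tag{4.1}
$$

The Schwarzschild metric of mass $m$ is given, for $\varrho\ge m/2$, by

$$
\nu_S=\log\frac{2\varrho-m}{2\varrho+m},\qquad \gamma_S=\Big(1-\frac{m^2}{4\varrho^2}\Big)^2|dx|^2 .
$$

It is smooth on $\mathbb R^2\times S^2$ when $t$ has period $8\pi m$.

Given $(s,b)\in\mathcal Q$, let $(A,\Phi)$ be an invariant monopole representing $s$, and let $\varrho=\min_j\varrho_j$. Put

$$
\nu=\varepsilon U+\sum_j\nu_S(\varrho_j).
$$

Let $\gamma$ equal $\gamma_S$ for $\varrho\le1$ and $|dx|^2$ for $\varrho\ge2$, interpolating with a fixed cutoff. Near $p_j$ we have $\nu=\nu_S+\varepsilon w_j$, with $w_j$ smooth and $w_0=w+O(\varepsilon^2)$ in $C^k$. We make two modifications.

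*Near the horizons.* Use the radial gauge centred at $p_j$, in which $A(p_j)=0$. Replace each of $f=w_j,A,\Phi$ by

$$
f(p_j)+\eta(\varrho_j/m)\big(f-f(p_j)\big),
$$

where $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$.

On $\varrho_j\le m$ the metric is now the Schwarzschild metric $\mathbf g_S$ defined by $(\nu_S+c,\gamma_S)$, where $c=\varepsilon w_j(p_j)$ is independent of $j$. Give $t$ the period $\beta=8\pi me^{-2c}$ and collapse the circles over the spheres $\varrho_j=m/2$. This defines a smooth 4-manifold $Z$, the *gluing space*, with a smooth metric $\mathbf g_0$.

*Near infinity.* Choose $R_\infty$ so large that $\Omega=\{r\ge R_\infty\}$ lies in $\{\varrho>2,\ |\Phi|>\frac12\}$. Let $\chi_\infty$ be a radial cutoff supported in $\Omega$ and equal to $1$ near infinity. Add $\chi_\infty y\,\mathsf e$ to $\Phi$, where

$$
y=n\Big(\frac{1-e^{-\mu r}}r-\mu\Big),\qquad |y|\lesssim\min(\mu^2r,\mu),\qquad |\nabla y|+r|\nabla^2y|\lesssim\min(\mu^2,r^{-2}).
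$$

Call the resulting matter fields $(A_0,\Phi_0)$. Near infinity,

$$
|\Phi_0|=v-n\,e^{-\mu r}/r+O(r^{-3}).\tag{4.2}
$$

The *pregluing configuration* $(\mathbf g_0,A_0,\Phi_0)$ is smooth on $Z$. It is invariant under $\Gamma\times\mathrm O(2)$, where $\mathrm O(2)$ acts on $t$, and from now on all fields are taken to be invariant. For $j\le2$ we have

$$
|\nabla^j(\mathbf g_0-\mathbf g_S)|\lesssim\varepsilon\varrho^{1-j}\quad(\varrho\le1),\qquad |\nabla^j(\mathbf g_0-dt^2-|dx|^2)|\lesssim\varepsilon\varrho^{-1-j}\quad(\varrho\ge2m).\tag{4.3}
$$

Moreover

$$
|F_0|+|\nabla\Phi_0|\lesssim(1+\varrho)^{-2},\qquad |\nabla F_0|+|\nabla^2\Phi_0|+|[\Phi_0,\nabla\Phi_0]|+|\mathrm{Rm}(\mathbf g_0)|\lesssim\varrho^{-2}.\tag{4.4}
$$

### 4.2. Sobolev spaces

Integrals over $Z$ are taken with respect to $\beta^{-1}d\mathrm{vol}$, which is close to $dx$ away from the horizons. Let $\omega=\varrho^{1/10}$ for $\varrho\le1$ and $\omega=\varrho^{3/5}$ for $\varrho\ge1$. Define

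$$
\|f\|_{\mathcal Y}^6=\int|\varrho^2\omega f|^6\varrho^{-3},\qquad \|h\|_{\mathcal X}=\|\nabla^2h\|_{\mathcal Y}+\|\varrho^{-1}\nabla h\|_{\mathcal Y}+\|\varrho^{-2}h\|_{\mathcal Y}.
$$

For a matter perturbation $u=(a,\phi)$ we add to the $\mathcal X$ norm the terms

$$
\|u^\perp\|_{\mathcal Y(\Omega)}+\|\nabla u^\perp\|_{\mathcal Y(\Omega)}+\lambda\|\phi\|_{\mathcal Y(\Omega)},
$$

which record the components that are massive.

We apply the Sobolev inequality at scale $\varrho$, unwrapping the circle if necessary, and at unit scale for $u^\perp$. This gives

$$
|h|+\varrho|\nabla h|\lesssim\omega^{-1}\|h\|_{\mathcal X},\qquad |u|+\varrho|\nabla u|+\varrho|[\Phi_0,u]|\lesssim\omega^{-1}\|u\|_{\mathcal X}.\tag{4.5}
$$

Note that $\omega^{-1}\lesssim\varepsilon^{-1/10}$. By Hölder's inequality,

$$
\int_{a\le\varrho\le2a}|f|\lesssim a\,\omega(a)^{-1}\|f\|_{\mathcal Y}.\tag{4.6}
$$

**Lemma 4.1.** *Let $\mathcal T_0$ and $\mathcal E_0$ be the values of $\mathcal T$ and $\mathcal E$ at the pregluing configuration. Then*

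$$
\|\operatorname{Ric}(\mathbf g_0)-2\varepsilon\mathcal T_0\|_{\mathcal Y}\lesssim\varepsilon^{17/10},\qquad \|\mathcal E_0\|_{\mathcal Y}\lesssim\varepsilon^{7/10}.
$$

*Also $|\operatorname{Ric}(\mathbf g_0)|\lesssim\varepsilon^2\varrho^{-2}+\varepsilon$ for $\varrho\le1$.*

*Proof.* For a monopole in flat space with $W=0$, we have $\mathcal T_{tt}=-\frac12|F|^2$ and $\mathcal T_{ij}=\frac12|F|^2\delta_{ij}$. Since $\Delta U=|F|^2$, the terms of (4.1) which are linear in $\varepsilon U$ cancel $2\varepsilon\mathcal T$.

On $2m\le\varrho\le1$, the Schwarzschild terms cancel among themselves. The largest remaining term is $\varepsilon\,d\nu_S\,dw_j=O(\varepsilon^2\varrho^{-2})$. By (4.3), $\mathcal E_0=O(\varepsilon\varrho^{-2})$ there. On $\varrho\le2m$ the cutoff $\eta$ produces errors $O(1)$ and $O(\varepsilon^{-1})$ in the two equations, which obey the same bounds. This region contributes $O(\varepsilon^2)$ and $O(\varepsilon)$ to the two norms.

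On $\varrho\ge1$ put $\Theta=(1+r)^{-2}\min(\mu^2,r^{-2})$, so that $\|\Theta\|_{\mathcal Y}\lesssim\mu^{7/5}\lesssim\varepsilon^{7/10}$. The remaining metric terms in the Einstein equation are $O(\varepsilon^2\varrho^{-4})$. By (4.2), the terms involving $y$ or $W$ are $O(\varepsilon\Theta)$.

In $\mathcal E_0$ the metric contributes $O(\varepsilon\varrho^{-4})$, and terms containing $\nabla\mathsf e$ or $\nabla\chi_\infty$ are $O(\mu^2)$ and rapidly decreasing. What is left near infinity is the multiple

$$
-\Delta y+\lambda(|\Phi_0|^2-v^2)|\Phi_0|
$$

of $\mathsf e$. Now $-\Delta y=n\mu^2e^{-\mu r}/r$, and by (4.2) this cancels the leading part of the second term. The remainder is $O(\Theta+\mu^2r^{-3})$. ∎

## 5. True solution

### 5.1. Gauge fixing

Write $\mathbf g=\mathbf g_0+h$ and $(A,\Phi)=(A_0,\Phi_0)+u$. Let $\mathsf Bh=-\operatorname{div}h+\frac12d\operatorname{tr}h$ and $D_0^*$ be taken at the pregluing configuration. Let $D$ and the symmetrized covariant derivative $\delta^*$ be taken at the perturbed one. Define

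$$
\mathcal P(h,u)=\big(2\operatorname{Ric}(\mathbf g)+2\delta^*\mathsf Bh-4\varepsilon\mathcal T,\ \ \mathcal E+DD_0^*u\big)=\mathcal P(0)+\mathcal L(h,u)+\mathcal N(h,u).
$$

Here $\mathcal L(h,u)=(\Delta_Lh,\mathcal Hu)$, where $\Delta_L$ is the Lichnerowicz Laplacian of $\mathbf g_0$ and

$$
\mathcal Hu=\nabla^*\nabla u-(\operatorname{ad}\Phi_0)^2u+\mathcal Ru+\big(\operatorname{Ric}(\mathbf g_0)a,\ W''(\Phi_0)\phi\big)\tag{5.1}
$$

is the linearization of the second component in $u$. The term $\mathcal Ru$ is a sum of brackets of $u$ with $F_0$ and $\nabla\Phi_0$. At a monopole in flat space with $W=0$, this operator is $L^*L$. The remainder $\mathcal N$ includes the linear couplings between $h$ and $u$.

There are two approximate cokernel elements. The functions

$$
X_i=\big(1+m^2/4\varrho_0^2\big)(x-p_0)_i
$$

are harmonic for $\mathbf g_S$. So the Hessian $k=\nabla^2X_1$, taken for $\mathbf g_S$, is trace-free and is annihilated by the Lichnerowicz Laplacian of $\mathbf g_S$. It satisfies $|\nabla^jk|\lesssim\varepsilon\varrho^{-2-j}$.

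Let $\tilde k$ be $k$ times a fixed non-negative bump function of $\varrho_0/m$ supported in $\varrho_0<m$, extended by symmetry to the other horizons. Let $\tilde\zeta$ be $\zeta$ times a fixed non-negative radial bump function supported in $\Omega$. Both are non-zero by unique continuation. The following is proved in Appendix A.

**Proposition 5.1.** *For small $\varepsilon$ there are operators $G:\mathcal Y\to\mathcal X$ and $\Pi:\mathcal Y\to\mathbb R\tilde k\oplus\mathbb R\tilde\zeta\subset\mathcal Y$ with $\mathcal LG=1+\Pi$. They act separately on the two components, are bounded uniformly in $\varepsilon$, and depend continuously on $(s,b)$. The scalar Laplacian of $\mathbf g_0$ also has a uniformly bounded right inverse $\mathcal Y\to\mathcal X$.*

### 5.2. The iteration

**Proposition 5.2.** *For small $\varepsilon$ and each $(s,b)\in\mathcal Q$, there is a smooth solution of*

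$$
\mathcal P(h,u)=(\kappa_1\tilde k,\ \kappa_2\tilde\zeta),\qquad \|h\|_{\mathcal X}\lesssim\varepsilon^{8/5},\qquad \|u\|_{\mathcal X}\lesssim\varepsilon^{7/10},\tag{5.2}
$$

*where $\kappa_1,\kappa_2$ are continuous real functions on $\mathcal Q$.*

*Proof.* We claim that on a set of the size given in (5.2), the two components of $\mathcal N$ satisfy

$$
\begin{aligned}
\|\mathcal N_1(h,u)-\mathcal N_1(h',u')\|_{\mathcal Y}&\lesssim\varepsilon\|h-h'\|_{\mathcal X}+\varepsilon\|u-u'\|_{\mathcal X},\\
\|\mathcal N_2(h,u)-\mathcal N_2(h',u')\|_{\mathcal Y}&\lesssim\|h-h'\|_{\mathcal X}+\varepsilon^{7/10}\|u-u'\|_{\mathcal X}.
\end{aligned}\tag{5.3}
$$

The terms are of four kinds. In each we bound one factor in $\mathcal Y$ and the others by (4.4) and (4.5).

1. The geometric terms of $\mathcal N_1$ are $h\nabla^2h$, $\nabla h\nabla h$ and $h^2\,\mathrm{Rm}$, with coefficients smooth in $h$. Their Lipschitz constant is $O(\varepsilon^{-1/10}\|h\|_{\mathcal X})=O(\varepsilon^{3/2})$.

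2. The rest of $\mathcal N_1$ is $-4\varepsilon(\mathcal T-\mathcal T_0)$. The perturbed fields satisfy $|F|+|\nabla\Phi|\lesssim\varrho^{-1}$ and $|W'|\lesssim\lambda$. The variations of $F$ and $\nabla\Phi$, multiplied by $\varrho^{-1}$, are bounded in $\mathcal Y$, and so is $\lambda\phi$. Hence $\mathcal T$ is uniformly Lipschitz from $\mathcal X$ to $\mathcal Y$.

3. The terms of $\mathcal N_2$ containing $h$ are $h\cdot(\nabla F,\nabla^2\Phi,[\Phi,\nabla\Phi])$ and $\nabla h\cdot(F,\nabla\Phi)$. They are Lipschitz in $h$ with constant $O(1)$, and in $u$ with constant $O(\varepsilon^{3/2})$.

4. The other terms of $\mathcal N_2$ have the forms $[u,\nabla u]$, $[u,[\Phi_0,u]]$, $[\Phi_0,[u,u]]$, $[u,[u,u]]$ and $O(\lambda|\phi|^2)$. Outside $\Omega$ they have Lipschitz constant $O(\|u\|_{\mathcal X})$, because $\varrho/\omega$ is bounded there. In $\Omega$, parallel components commute. So up to rapidly decreasing coefficients, each term contains a factor $u^\perp$, $\nabla u^\perp$ or $\lambda\phi$, and the same bound follows.

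This proves (5.3). Now put $(h,u)=Gf$. The equation $\mathcal P(Gf)=\Pi f$ is equivalent to

$$
f=-\mathcal P(0)-\mathcal N(Gf).
$$

Use the norm $\varepsilon^{-9/10}\|f_1\|_{\mathcal Y}+\|f_2\|_{\mathcal Y}$. By Lemma 4.1, $\mathcal P(0)$ has size $O(\varepsilon^{7/10})$. By (5.3), the right side has Lipschitz constant $O(\varepsilon^{1/10})$ on a ball of that size. The fixed point depends continuously on the parameters. The system is elliptic and the solution is locally in $W^{2,6}\subset C^{1,1/3}$, so it is smooth. ∎

**Lemma 5.3.** *If $\kappa_1=\kappa_2=0$ and $\varepsilon$ is small, then $(\mathbf g,A,\Phi)$ solves (1.1)–(1.2).*

*Proof.* Gauge invariance gives $D^*\mathcal E=0$, so $D^*D(D_0^*u)=0$. Since $D_0^*u$ tends to zero at infinity, it vanishes by the maximum principle. Hence $\mathcal E=0$.

The stress tensor is then conserved. The contracted Bianchi identity, applied to the first equation, gives $\nabla^*\nabla\xi=\operatorname{Ric}(\mathbf g)\xi$ for $\xi=\mathsf Bh$. The same equation shows that $\|\operatorname{Ric}(\mathbf g)\|_{\mathcal Y}\lesssim\varepsilon$.

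The right inverse for the scalar Laplacian persists under the perturbation $h$. So there is a decaying function $f$ with $-\Delta_{\mathbf g}f=|\operatorname{Ric}(\mathbf g)|$ and $\sup|f|\lesssim\varepsilon^{9/10}$. Kato's inequality and the maximum principle give $|\xi|\le f\sup|\xi|$. Therefore $\xi=0$. ∎

### 5.3. Balancing

**Proposition 5.4.** *Up to positive factors, and uniformly on $\mathcal Q$,*

$$
\kappa_1=-\partial_b\mathcal V+o(1),\qquad \kappa_2=\partial_s\mathcal V+o(1).
$$

*Proof.* Put $d=\varepsilon^{1/2}$. Let $\chi=\chi(\varrho/d)$ equal $1$ for $\varrho\le d$ and $0$ for $\varrho\ge2d$.

*The force on a black hole.* Pair the first equation of (5.2) with $\chi k$ near $p_0$. The right side gives a positive multiple of $\kappa_1$. By (4.6), pairing with $\chi k$ has norm $O(\varepsilon^{-1/10})$ on $\mathcal Y$. We first show that all terms except $2\operatorname{Ric}(\mathbf g_0)$ contribute $o(\varepsilon^2)$.

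- The terms nonlinear in $h$ contribute $O(\varepsilon^{-1/5}\|h\|_{\mathcal X}^2)=O(\varepsilon^3)$.
- In the term $\Delta_Lh$, replacing $\mathbf g_0$ by $\mathbf g_S$ costs $O(\varepsilon^3)$, by (4.3). After integration by parts only the shell $d\le\varrho\le2d$ remains, and it contributes $O(\varepsilon\,d^{-11/10}\|h\|_{\mathcal X})=O(\varepsilon^{41/20})$.
- Since $|\mathcal T|\lesssim1+\varepsilon^{7/5}\varrho^{-11/5}$, the term $\varepsilon\mathcal T$ contributes $O(\varepsilon^2d+\varepsilon^{11/5})$.

Let $\mathsf G$ be the Einstein tensor of $\mathbf g_0$. With respect to $\mathbf g_0$, the trace of $k$ and the difference $\nabla^2X_1-k$ are both $O(\varepsilon)$. Using Lemma 4.1 and then $\operatorname{div}\mathsf G=0$, we find

$$
\int\langle\operatorname{Ric}(\mathbf g_0),\chi k\rangle=\int\chi\langle\mathsf G,\nabla^2X_1\rangle+o(\varepsilon^2)=-\int\mathsf G(\nabla\chi,\nabla X_1)+o(\varepsilon^2).
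$$

By (4.1), $\mathsf G_{ij}=\mathsf G(\gamma)_{ij}-2\nu_i\nu_j+|d\nu|_\gamma^2\gamma_{ij}$, and this vanishes for $(\nu_S,\gamma_S)$. So on the shell, with $\hat x=(x-p_0)/\varrho$,

$$
\mathsf G_{ij}=-\frac{2\varepsilon m}{\varrho^2}\big(\hat x_i\partial_jw+\hat x_j\partial_iw-(\hat x\cdot\nabla w)\delta_{ij}+o(1)\big).
$$

Hence $\mathsf G(\hat x,\partial_1)=-2\varepsilon m\varrho^{-2}(\partial_1w(p_0)+o(1))$, and the integral equals

$$
-8\pi M\varepsilon^2\big(\partial_1w(p_0)+o(1)\big).
$$

By (3.3), this proves the first formula.

*The force on the monopole.* Pair the second equation with $(1-\chi)\zeta$. The right side gives a positive multiple of $\kappa_2$. This pairing is uniformly bounded on $\mathcal Y$, so by (5.3) the term $\mathcal N_2$ contributes $O(\varepsilon^{7/5})$.

In $\mathcal Hu$, the term $W''\phi$ contributes $O(\lambda\|u\|_{\mathcal X})$, because $\zeta=O(r^{-3})$. By (4.3) and the bounds on $y$, replacing the rest of $\mathcal H$ by the flat operator $L^*L$ costs $O(\varepsilon^{1/2}\|u\|_{\mathcal X})$. Since $L\zeta=0$, integration by parts leaves only the shells. These contribute $O(d^{9/10}\|u\|_{\mathcal X})=O(\varepsilon^{23/20})$. All these terms are $o(\varepsilon)$.

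It remains to pair with $\mathcal E_0$. Writing $(a,\phi)=(1-\chi)\zeta$, this pairing is the first variation

$$
\int\Big(e^{2\nu}\langle F,d_Aa\rangle_\gamma+\langle\nabla\Phi_0,\nabla\phi+[a,\Phi_0]\rangle_\gamma+e^{-2\nu}\langle W'(\Phi_0),\phi\rangle\Big)d\mathrm{vol}_\gamma ,
$$

in which $A$ is the connection of the monopole. It vanishes when $\gamma$ is flat and $\nu$, $y$ and $W$ are zero. We restore these four in turn.

- The deviation of $\gamma$ from the flat metric contributes $O(\varepsilon^2)$.
- We have $e^{2\nu}-1=2\varepsilon(U-M\sum\varrho_j^{-1})+O(\varepsilon^2\varrho^{-2})$. By (3.1), this contributes $\varepsilon\int(U-M\sum\varrho_j^{-1})\Delta\dot U+o(\varepsilon)$.
- The term linear in $y$ is the Hessian of the flat energy on the pair $(0,\chi_\infty y\mathsf e)$, $\zeta$. It is zero, since $\zeta$ solves the linearized equations and the boundary term at radius $r$ is $O(r^{-2})$. The term quadratic in $y$ contains $\nabla\mathsf e$ and is $O(\mu^4)$.
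- The function $|\Phi_0|^2-v^2$ is uniformly $O((1+r)^{-1})$ and converges pointwise to $2U$. By dominated convergence, the potential contributes $2\lambda\int U\dot U+o(\lambda)$.

By (3.2), the total is $\varepsilon(\partial_s\mathcal V+o(1))$. ∎

*Proof of Theorem 1.1.* By Propositions 3.1 and 5.4, for small $\varepsilon$ the function $\kappa_2$ has opposite signs on the sides $s=s_0,s_1$ of $\mathcal Q$. Likewise $\kappa_1$ has opposite signs on the other two sides. By the Poincaré–Miranda theorem they have a common zero. Lemma 5.3 then gives a smooth invariant solution of (1.1)–(1.2) on $Z$.

By $\mathrm O(2)$-invariance, $\mathbf g=N^2dt^2+g$, and $(A,\Phi)$ is pulled back from $\Sigma=Z/\mathrm O(2)$. This is the complement of $n$ balls in $\mathbb R^3$. The function $N$ vanishes exactly on the $n$ fixed spheres, where smoothness of $\mathbf g$ gives $|dN|=2\pi/\beta\ne0$. Thus $-N^2dt^2+g$ is a static solution with $n$ non-degenerate horizons.

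Asymptotic flatness and the value of the charge follow from (4.2), (4.3) and (5.2). Since $\sup|h|\lesssim\varepsilon^{3/2}$, each horizon has area $16\pi m^2(1+o(1))$.

By (4.5) and the bounds on $y$, the fields $F$ and $\nabla\Phi$ differ from those of the monopole by $o(1)$ in $L^2$. By (4.2) and the bound on $\lambda\phi$, we have $\int W=o(1)$. So the energy of the matter is $4\pi n+o(1)$. Finally we rescale to $v=1$, as at the start of §4. ∎

## Appendix A. Linear analysis

We prove Proposition 5.1 by inverting $\mathcal L$ on each model space and patching. Both exponents in $\omega$ lie strictly between $0$ and $1$, so the corresponding rates lie between the indicial roots $0$ and $-1$ of the three-dimensional Laplacian. By [LM] and the maximum principle, the flat Laplacian is an isomorphism $\mathcal X\to\mathcal Y$ on $\mathbb R^3\setminus\{p_j\}$, with inverse the Newton potential. This is the outer model for $\Delta_L$ and for the scalar Laplacian.

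### A.1. Linear analysis at the monopole

Let $E(a,\phi)=(0,\chi_\infty\phi^\parallel)$. The outer model for $\mathcal H$ is $H_\mu=L^*L+\mu^2E$.

**Lemma A.1.** *For small $\mu$ and invariant $f\in\mathcal Y$, there are unique $u\in\mathcal X$ and $\kappa\in\mathbb R$ with $H_\mu u=f+\kappa\tilde\zeta$ and $\int\langle u,\tilde\zeta\rangle=0$. They satisfy $\|u\|_{\mathcal X}+|\kappa|\lesssim\|f\|_{\mathcal Y}$.*

*Proof.* Write $H_\mu=P_\mu+\mathcal R$, where $P_\mu=\nabla^*\nabla-(\operatorname{ad}\Phi)^2+\mu^2E$. The zeroth order part of $P_\mu$ is non-negative. For $f\in C_c^\infty$, the Lax–Milgram lemma solves $P_\mu u=f$, and Kato's inequality bounds $|u|$ by the Newton potential of $|f|$. Thus $\|\varrho^{-2}u\|_{\mathcal Y}\lesssim\|f\|_{\mathcal Y}$.

On bounded sets, interior estimates at scale $\varrho$ control the derivatives. On a distant ball of radius $r/2$, choose a gauge in which $\mathsf e$ is constant and $|A|+r|\nabla A|\lesssim1/r$. Each component of $P_\mu$ is then $-\Delta+\theta^2$ with $\theta\in\{0,\mu,1\}$, up to terms $O(r^{-1})(|u^\perp|+|\nabla u^\perp|)$ and terms with rapidly decreasing coefficients. These can be absorbed in the standard $L^6$ estimate

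$$
\|\nabla^2u\|+\theta\|\nabla u\|+\theta^2\|u\|\lesssim\|(-\Delta+\theta^2)u\|+r^{-2}\|u\|,
$$

in which the left side is taken on a smaller concentric ball, and which is uniform in $\theta$. Summing over balls gives $\|u\|_{\mathcal X}\lesssim\|f\|_{\mathcal Y}$.

The points $p_j$ are removable singularities for solutions in $\mathcal X$, so the maximum principle gives uniqueness. Hence $P_\mu^{-1}:\mathcal Y\to\mathcal X$ exists and is uniformly bounded.

At infinity, $\mathcal Ru$ is $O(r^{-2}|u^\perp|)$ plus a rapidly decreasing multiple of $u$. So $\mathcal RP_\mu^{-1}$ is compact on $\mathcal Y$. It is also norm continuous at $\mu=0$. Indeed,

$$
P_\mu^{-1}-P_0^{-1}=-P_0^{-1}\mu^2EP_\mu^{-1},\qquad \mu^2r^{-1/2}\le\mu^{1/2}(\mu^2+r^{-2}).
$$

The difference is therefore $O(\mu^{1/2})$ in the space where the exponent $3/5$ is replaced by $1/10$, and $\mathcal R$ maps that space boundedly to $\mathcal Y$.

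It now suffices to treat $\mu=0$, where $L^*L$ is Fredholm of index zero. If $L^*Lu=0$, then $Lu$ decays and is annihilated by $LL^*$. So $Lu=0$, by (M3) and the maximum principle. By (M2) and Proposition 2.1(c), $u$ is a multiple of $\zeta$. The range is orthogonal to $\zeta$, and $\int\langle\zeta,\tilde\zeta\rangle>0$. The lemma follows. ∎

### A.2. Linear analysis at Schwarzschild

On the Schwarzschild manifold we use the weight $\omega=\varrho^{1/10}$ throughout. The two norms scale in the same way, so we may take $m=1$.

On circle-invariant tensors, $\nabla^*\nabla$ is asymptotic to the flat three-dimensional Laplacian. By [LM], the maximum principle and duality, it is an isomorphism $\mathcal X\to\mathcal Y$. This is the inner model for $\mathcal H$ and for the scalar Laplacian.

The operator $\Delta_L$ is a compact perturbation of $\nabla^*\nabla$, so it has index zero. Its kernel is found by the method of Regge and Wheeler [ReW].

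**Lemma A.2.** *The $\mathrm O(2)$-invariant kernel of $\Delta_L$ in $\mathcal X$ is spanned by the Hessians $\nabla^2X_i$, $i=1,2,3$.*

*Proof.* Use a radial coordinate $z\ge1$ in which $\gamma=dz^2+\varpi g_{S^2}$ and $\nu'=1/\varpi$, where $\varpi=z^2-1$.

Let $\Delta_Lh=0$. Then $\mathsf Bh$ is a decaying harmonic 1-form, so it vanishes, and $h$ solves the linearized vacuum equations. We may assume that $h$ is built from a single spherical harmonic $Y$ of degree $l$. Put $\Lambda=l(l+1)$. We show that $h$ is the Lie derivative of the metric along a smooth invariant vector field $V=O(z^{9/10})$.

*Odd parity.* Here $h$ has a mixed component $j\odot*dY$, with $j$ an invariant 1-form on $\mathbb R^2$. For $l\ge2$ it also has a trace-free angular component. A vector field $\eta\,{*\nabla Y}$ with $\eta=O(z^{-1/10})$ removes the angular component, and the Codazzi equation then reads $(\Lambda-2)j=0$. For $l=1$ the field $*\nabla Y$ is Killing on $S^2$, and we remove $j$ by integrating $d\eta=j/(z+1)^2$ from infinity.

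*Even parity.* The trace-free angular component (for $l\ge2$) and the mixed component (for $l\ge1$) are removed by a smooth vector field of size $O(z^{9/10})$, determined by these components and their first derivatives. This leaves

$$
\dot\nu=uY,\qquad \dot\gamma=PY\,dz^2+QY\varpi\,g_{S^2}.
$$

The functions $u,P,Q$ are smooth on $[1,\infty)$ and $O(z^{-1/10})$. Smoothness of $h$ at the fixed sphere gives $P(1)=4u(1)$.

We linearize $\Delta_\gamma\nu=0$, and the Gauss, Codazzi and trace-free angular parts of $\operatorname{Ric}(\gamma)=2\,d\nu^2$. This gives, in that order,

$$
(\varpi u'+Q-P/2)'=\Lambda u,\qquad 2zQ'-(\Lambda-2)Q-2P=4u',
$$

$$
\varpi Q'=zP-4u\quad(l\ge1),\qquad P=0\quad(l\ge2).
$$

If $l\ge2$, then $(\varpi u')'=(\Lambda+4/\varpi)u$, with $u$ vanishing at $1$ and at infinity. So $u=0$, and then $Q=0$.

If $l=1$, the second and third equations give $P=2(\varpi u)'$ and $Q'=2zu'+4u$. These say that $h$ is generated by

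$$
V=\varpi uY\,\partial_z+(zu-Q/2)\nabla^{S^2}Y .
$$

If $l=0$, subtract the Lie derivative along $\varpi u\,\partial_z$. This leaves $\tilde u=0$, $\tilde Q=Q-2zu$ and $\tilde P=P-2(\varpi u)'$. The first two equations give $\tilde Q=c+c'z$ and $\tilde P=c+2c'z$. Since $\tilde Q=o(z)$ and $\tilde P(1)=0$, both constants vanish.

In the last two cases $(\varpi u)'=P/2$, so $\varpi u=O(z^{9/10})$ and $V$ has the stated growth.

Finally, $\mathsf Bh=0$ gives $\nabla^*\nabla V=0$. The flat Laplacians of the Cartesian components of $V$ are therefore $O(z^{-21/10})$. Since $V$ grows sublinearly, it tends to a constant vector. Subtracting a combination of the $\nabla X_i$ leaves a decaying harmonic vector field, which is zero. ∎

Only $k=\nabla^2X_1$ is invariant under the stabilizer of $p_0$. By self-adjointness, the invariant range is the annihilator of $k$. Hence $\Delta_L$ has a bounded right inverse modulo $\tilde k$. We normalize it by requiring solutions to be orthogonal to $\tilde k$.

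### A.3. Parametrices

*Proof of Proposition 5.1.* Split $f=f_{\rm in}+f_{\rm out}$ along $\varrho=\varepsilon^{1/2}$. Let $G_{\rm in}$ and $G_{\rm out}$ be the model inverses constructed above.

Choose cutoffs $\chi_{\rm in}$ and $\chi_{\rm out}$, equal to $1$ on the supports of $f_{\rm in}$ and $f_{\rm out}$, and supported in $\varrho\le\varepsilon^{1/4}$ and $\varrho\ge\varepsilon^{3/4}$ respectively. Taking them to be functions of $\log\varrho/\log\varepsilon$, we have $|\nabla^j\chi|\lesssim\varrho^{-j}|\log\varepsilon|^{-1}$ for $j=1,2$. Set

$$
G'f=\chi_{\rm in}G_{\rm in}f_{\rm in}+\chi_{\rm out}G_{\rm out}f_{\rm out}.
$$

The commutators of $\mathcal L$ with the cutoffs have norm $O(|\log\varepsilon|^{-1})$ from $\mathcal X$ to $\mathcal Y$.

On the support of $\chi_{\rm in}$, the operator $\mathcal L$ differs from its model by $o(1)$ in this norm. This follows from (4.3), since $A_0=O(\varrho)$ and the matter terms in (5.1) have bounded coefficients.

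On the support of $\chi_{\rm out}$, the metric contributes $O(\varepsilon^{1/4})$, and the change from $\Phi$ to $\Phi_0$ contributes $O(\mu)$. Also

$$
\big|(0,W''(\Phi_0)\phi)-\mu^2Eu\big|\lesssim\lambda\big(\mu+(1+r)^{-1}\big)|\phi|\lesssim\mu\big(\mu^2+(1+r)^{-2}\big)|\phi| ,
$$

which again contributes $O(\mu)$.

The cutoffs equal $1$ on the supports of $\tilde k$ and $\tilde\zeta$ respectively. Hence $\mathcal LG'=1+\Pi'+o(1)$, with $\Pi'$ bounded and taking values in $\mathbb R\tilde k\oplus\mathbb R\tilde\zeta$. A Neumann series removes the error. The same argument, with no cokernel, applies to the scalar Laplacian.

For continuity, note that the construction is gauge covariant. Near any point of $\mathcal Q$ we may therefore use the invariant Coulomb representatives given by (M2). Identify the spaces $Z$ by equivariant diffeomorphisms which translate the balls $\{\varrho_j\le2\}$, fix $x$ outside a compact set, and rescale $t$. For fixed $\varepsilon$, the pregluing configuration and all the operators above then depend continuously on $(s,b)$ in norm. ∎
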